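\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\def\E{\mathrm{E}}
\def\Pn{\mathbb{P}_n}
\def\bZ{\mathbf{Z}}
\def\bU{\mathbf{U}}
\def\bD{\mathbf{D}}
\def\bd{\mathbf{d}}
\def\eps{\epsilon}
\def\tO{\tilde{O}}
\def\proof{\noindent{\bf Proof:} }
\def\qed{\hfill$\square$\medskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}\medskip}

\begin{document}

\begin{center}
\large\bf Efficient survival analysis in the shared frailty model\\
with an arbitrary unknown frailty distribution
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Summary}
Efficient inference in the shared frailty model has required a parametric
family for the frailty. We show that no such family is needed. With both the
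frailty distribution and the baseline hazard unspecified, we construct
estimators of the regression coefficients, the cumulative baseline hazard and
conditional joint survival probabilities that are $n^{1/2}$-consistent,
asymptotically normal and semiparametrically efficient. A consistent covariance
estimator is given in closed form. The result holds for every frailty
distribution that is not concentrated at zero, with no condition on moments,
tails, smoothness or support. Covariates may be constant within families, and
censoring may depend on the covariates and be correlated within families. A
positive fraction of the families must have at least two members, and this
condition cannot be removed.

\medskip\noindent{\it Key words:} Correlated failure times; Frailty model;
Nonparametric mixture; One-step estimator; Semiparametric efficiency.

\section{Introduction}
Failure times of relatives, or of paired organs, tend to be dependent. The
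shared frailty model accounts for this by multiplying the Cox hazards of all
members of a family by a common unobserved variable. The distribution of this
variable determines the form of the dependence, and there is seldom a
scientific reason to prefer one distribution to another.

Large-sample theory has mostly been developed for a known parametric family.
Murphy (1994, 1995) and Parner (1998) treated the gamma family. Gorfine, Zucker
and Hsu (2006) gave asymptotically normal pseudo-likelihood estimators for a
general parametric family with finite moments, and Zeng and Lin (2007) obtained
efficient maximum likelihood estimators for a broad class of parametric random
effects. The consequences of choosing the wrong family have been assessed
mainly by simulation (Glidden and Vittinghoff, 2004; Hsu et al., 2007). Gorfine
and Zucker (2023) review the area.

Less is known when the family is left open. Heckman and Singer (1984) proved
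consistency of maximum likelihood with a parametric baseline hazard.
Information bounds for that case were studied by Hahn (1994) and by Ridder and
Woutersen (2003), and van der Vaart (1996) proved efficiency in a model for
uncensored exponential pairs. With a nonparametric baseline hazard, Honor\'e
(1993) showed that two failure times per unit identify the model without moment
conditions. Horowitz (1999), for single failure times, and Horowitz and Lee
(2004), for repeated ones, gave estimators of the baseline that converge more
slowly than $n^{-1/2}$. The rate $n^{-1/2}$ has been obtained by methods that
exploit variation of the covariates within a unit or over time (Holt and
Prentice, 1974; Chen, 2010; Hausman and Woutersen, 2014). Discrete frailty
distributions have been fitted by the EM algorithm (Gasperoni et al., 2020). To
our knowledge, no efficient estimator has been given for censored family data
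when both the baseline hazard and the frailty distribution are unspecified,
even under moment conditions.

This paper gives such an estimator, valid for all frailty distributions.
Section 2 describes it and Section 3 states the main theorem. Section 4 gives
examples and shows two respects in which the theorem cannot be extended.
Section 5 contains some remarks, and the proofs are in the Appendix.

\section{The Proposed Approach}
There are $n$ independent families. We describe one of them and omit its index.
It has $m$ members with covariates $Z_j\in\mathbb{R}^p$, failure times $T_j^0$
and censoring times $C_j\le\tau$. We observe $\bZ=(m,Z_1,\ldots,Z_m)$,
$T_j=\min(T_j^0,C_j)$ and $\delta_j=I(T_j^0\le C_j)$. Given $\bZ$ and a frailty
$W\ge0$, the failure times are independent with cumulative hazards
$$
W r_j\Lambda(t),\qquad r_j=\exp(\beta^TZ_j).
$$
The frailty is independent of $\bZ$ and has an unknown distribution $G$. Since
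$\E W$ may be infinite, we fix the scale by $\Lambda(\tau)=1$. Write
$$
L(h)=\E e^{-hW},\qquad \phi_k=(-1)^kL^{(k)},\qquad \psi_k=\phi_{k+1}/\phi_k,
$$
$$
N=\sum_j\delta_j,\qquad R=\sum_jr_j,\qquad H=\sum_jr_j\Lambda(T_j),\qquad
T_*=\min_jT_j .
$$
The parameter is $\theta=(\beta,\Lambda,L)$, with true value $\theta^\circ$,
and the likelihood of the family is
\begin{equation}\label{like}
\phi_N(H)\prod_j\{r_j\,d\Lambda(T_j)\}^{\delta_j}.
\end{equation}

Let $M$ be the largest family size, and let $h^*$ be the essential supremum of
$R$ at $\beta^\circ$. By a {\it target} $\chi(\theta)$ we mean a component of
$\beta$, a value $\Lambda(t)/\Lambda(\tau)$, or a quantity
\begin{equation}\label{target}
\log L\Big\{\sum_je^{\beta^Tz_j}\Lambda(t_j)\Big\}
-\log L\Big\{\sum_je^{\beta^Tz_j}\Lambda(s_j)\Big\}
\end{equation}
in which the two arguments of $L$ lie in $(0,h^*)$ at $\theta^\circ$. For
$s_j\le t_j$, (\ref{target}) is the log probability that the members of a
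family with covariates $z_j$ survive to ages $t_j$, given that they have
survived to ages $s_j$.

Steps I--IV below give a preliminary estimator $\tilde\theta$, and Step V makes
it efficient. We set aside $\lfloor n^{1/2}\rfloor$ families, which serve only
to choose one time point in Step V, and write $\Pn$ for the average over the
others. Let $Y_j(t)=I(T_j\ge t)$ and $N_j(t)=\delta_jI(T_j\le t)$, and let
$\mathcal B$ be a compact set containing $\beta^\circ$.

\begin{description}
\item[Step I:]
Maximize over $\mathcal B$ the within-pair log partial likelihood (Holt and
Prentice, 1974)
$$
\Pn\sum_{j\ne l}\delta_jY_l(T_j)\log\{r_j/(r_j+r_l)\}.
$$
Let $w_j$ be the value of $r_j/R$ at any maximizer.

\item[Step II:]
Fix $t_0\in(0,\tau)$. Put $\mathcal I=(t_0,\tau]$ and
$Q_n(t,ds)=\Pn\sum_{j\ne l}w_lY_l(t)\,dN_j(s)$. Let $\tilde\Lambda$ be the
nondecreasing step function with $\tilde\Lambda(0)=0$ and
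$\tilde\Lambda(\tau)=1$ that solves
\begin{equation}\label{balance}
Q_n(s,\mathcal I)\,d\tilde\Lambda(s)
=\int_{t\in\mathcal I}Q_n(t,ds)\,d\tilde\Lambda(t),\qquad 0<s\le\tau .
\end{equation}
On $\mathcal I$ this linear system says that $d\tilde\Lambda$ is stationary for
the Markov chain with jump rates $Q_n$. The jumps before $t_0$ are then
explicit.

\item[Step III:]
For each $\beta$ put $\xi_j=r_j\tilde\Lambda(T_j)$,
$\bar Y(x,z)=\Pn\sum_jI(\xi_j\ge x,Z_j\le z)$ and
$$
\Gamma_n(\beta;h,z)=\Pn\sum_j\delta_j\xi_jI(\xi_j\le h)
\{I(Z_j\le z)\bar Y(\xi_j,\infty)-\bar Y(\xi_j,z)\}.
$$
Let $\tilde\beta$ minimize $\sup_{h,z}|\Gamma_n(\beta;h,z)|$ over $\mathcal B$,
to within $1/n$.

\item[Step IV:]
Put $\xi_*=R\tilde\Lambda(T_*)$, with $R$ evaluated at $\tilde\beta$. Let
$\delta_*$ indicate a failure at $T_*$, and let $h_n=(\log n)^{-2}$. Let
$\tilde L$ minimize, to within $1/n$ and over all Laplace transforms $L$ of
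distributions on $[0,\infty)$,
\begin{equation}\label{fitL}
\sup_{h\ge h_n}\Big|\Pn\delta_*I(h_n<\xi_*\le h)
+\int_{h_n}^h\Pn I(\xi_*\ge x)\,d\log L(x)\Big|.
\end{equation}
\end{description}

Step II rests on the cancellation of the frailty between two members observed
at different ages. This cancellation also underlies the work of Honor\'e
(1993), Woutersen (2000) and Horowitz and Lee (2004). Recovering a measure from
pairwise ratios as a stationary law is analogous to the ranking method of
Negahban et al.\ (2017). Step III is a minimum-distance version of the rank
method of Tsiatis (1990).

For the last step we need the scores. A {\it direction} is a triple
$v=(b,a,q)$, where $b\in\mathbb{R}^p$, $a$ is a bounded function on $[0,1]$,
and $q$ is infinitely differentiable on $(0,\infty)$. Write $A(x)=\int_0^xa$.
Along the path $(\beta+sb,\ \Lambda+sA\circ\Lambda,\ Le^{sq})$, let
$\dot\chi_\theta(v)$ be the derivative of $\chi$ at $s=0$. The derivative of the
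logarithm of (\ref{like}) is, with $x_j=\Lambda(T_j)$,
\begin{equation}\label{score}
S_\theta v=\sum_j\delta_j\{b^TZ_j+a(x_j)\}
-\psi_N(H)\sum_jr_j\{x_jb^TZ_j+A(x_j)\}
+\frac{(Lq)^{(N)}(H)}{L^{(N)}(H)} .
\end{equation}
For heavy-tailed frailties this score is unstable at early times. We therefore
use the likelihood conditional on the whole family being at risk beyond a small
landmark time $t_n$. Its score is
\begin{equation}\label{cscore}
I(T_*>t_n)\{S_\theta v-c_\theta(v,\bZ)\},
\end{equation}
where $c_\theta(v,\bZ)$ is (\ref{score}) evaluated at $T_j=t_n$ and
$\delta_j=0$ for all $j$.

Let $J=\lceil n^{1/10}\rceil$ and $\rho=J^{-1/2}$. Let $v_k=(b_k,a_k,q_k)$,
$k=1,\ldots,p+2J$, be the following directions, each with one nonzero
component: the $p$ coordinate vectors $b$, and, for $l=1,\ldots,J$,
$$
a(x)=\sqrt2\cos(\pi lx),\qquad q(h)=l^{-M-3}\cos\{\pi lh/(1+h)\}.
$$

\begin{description}
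\item[Step V:]
Apply Steps I and II to the families set aside, and let $t_n$ be the first time
at which the resulting cumulative hazard reaches $1/\log n$. Let $\bU_\theta$
be the vector of scores (\ref{cscore}) in the directions $v_k$, and let
$\bd_\theta$ have entries $\dot\chi_\theta(v_k)$. With
$\tilde\theta=(\tilde\beta,\tilde\Lambda,\tilde L)$, put
\begin{equation}\label{est}
\hat\bD=\Pn\bU_{\tilde\theta}\bU_{\tilde\theta}^T
+\Big(\int_0^{\tilde\Lambda(t_n)}a_ka_{k'}\Big)_{k,k'}+\rho\mathbf I,
\qquad
\hat\chi=\chi(\tilde\theta)+\bd_{\tilde\theta}^T\hat\bD^{-1}\Pn\bU_{\tilde\theta}.
\end{equation}
\end{description}
Thus the correction is a single penalized least squares fit. For several
targets, $\bd_\theta$ has one column per target. With probability tending to
one all the steps are well defined; otherwise the estimator may be defined
arbitrarily.

\section{Large-Sample Study}
The assumptions are listed in Section 6.1. The only one that restricts $G$ is
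$\Pr(W>0)>0$.

\begin{theo}
Let Assumptions 1--5 hold, and let $\chi$ be a finite vector of targets. In the
model in which $\beta$, $\Lambda$, $G$ and the law of the covariates and
censoring times are all unknown, $\chi$ is pathwise differentiable, with a
square-integrable efficient influence function $\ell^*$. The estimator
(\ref{est}) satisfies
$$
n^{1/2}\{\hat\chi-\chi(\theta^\circ)\}=n^{-1/2}\sum_{i=1}^n\ell^*_i+o_p(1),
$$
where $\ell_i^*$ is the value of $\ell^*$ for family $i$. Hence $\hat\chi$ is
regular, asymptotically normal and semiparametrically efficient. The limiting
covariance matrix $\E\ell^*\ell^{*T}$ is consistently estimated by
$\bd_{\tilde\theta}^T\hat\bD^{-1}\bd_{\tilde\theta}$.
\end{theo}

Efficiency is meant in the sense of the convolution theorem for a tangent set
that is a convex cone (van der Vaart, 1998, Theorem 25.20 and Lemma 25.23). The
limit law of every regular estimator is the convolution of
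$N(0,\E\ell^*\ell^{*T})$ with another law. This formulation allows one-sided
paths, so it also applies when $G$ is discrete or degenerate.

The proof uses three facts about the preliminary estimators, which are stated
precisely in Section 6.3.
\begin{description}
\item[A.] $\tilde\Lambda$ converges uniformly at rate $n^{-1/2}$.
\item[B.] $\tilde\beta$ converges at rate $n^{-1/2}$.
\item[C.] Away from zero, every derivative of $\log\tilde L$ converges at rate
$n^{-1/2+\eta}$ for all $\eta>0$.
\end{description}
Claim C follows from the analyticity of Laplace transforms, and it is the
reason why $G$ need not be smooth. The main difficulty is to show that
conditioning at the landmark loses no information in the limit, however
irregular the upper tail of $G$ may be. This is Lemma 4. Its proof uses the
fact that the derivatives of any Laplace transform satisfy a doubling
inequality along some sequence of scales tending to zero.

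\section{Examples}
In the diabetic retinopathy study analyzed by Gorfine et al.\ (2006), each
patient has one treated and one untreated eye. For such a design, Theorem 1
gives efficient Wald intervals for the treatment effect without the gamma
assumption. In a twin study of an exposure shared by both twins, the
within-pair partial likelihood carries no information on $\beta$, but the
theorem still applies. With no covariates ($p=0$), differences of the
quantities (\ref{target}) give efficient estimators of the association ratios
$\mathcal S(s,t)\mathcal S(s',t')/\{\mathcal S(s,t')\mathcal S(s',t)\}$ at ages in
$(0,\tau)$, where $\mathcal S$ is the joint survival function. In each case the
same estimator serves for gamma, log-normal, positive stable and discrete
frailties, for frailties with a cured fraction, and for independent failure
times.

The condition $M\ge2$ is necessary. Suppose $m\equiv1$ and $0<\alpha<1$. Then
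$h\mapsto L(h^\alpha)$ is a Laplace transform, and $(\beta,\Lambda,L)$ and
$(\beta/\alpha,\Lambda^{1/\alpha},L(h^\alpha))$ give the same distribution of the
data (cf.\ Hougaard, 1986).

Dependence is often summarized by the frailty variance. For small families this
parameter cannot be added to the list of targets.

\begin{pro}
Let Assumptions 1--5 hold, with $M\le3$ and $\E W^2<\infty$. There is no regular
$n^{1/2}$-consistent estimator of $\mathrm{Var}(W)/(\E W)^2$.
\end{pro}

\section{Discussion}
The parametric frailty assumption can be dropped while retaining the rate
$n^{-1/2}$, normal limits and an explicit variance estimator, and the
information bound of the larger model is attained at every frailty
distribution. The values of $J$, $\rho$ and $t_n$ were chosen for the proof. We
have not studied finite-sample performance, and we do not claim that the normal
approximation is uniform in $G$. The theorem concerns bounded family sizes and
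time-independent covariates. It covers survival probabilities conditional on
survival to a positive age, but not unconditional ones, which involve $L$
arbitrarily close to zero.

\section{Appendix: Asymptotic Theory}

\subsection{Assumptions and Background}
\begin{enumerate}
\item The families are independent and identically distributed. The size $m$ is
bounded, and the largest value $M$ that it takes with positive probability is
at least 2.
\item The $Z_j$ are bounded. There are no $b\ne0$ and $c\in\mathbb{R}$ such that
almost surely $b^TZ_j=c$ for all $j$. The vector $\beta^\circ$ is interior to
$\mathcal B$.
\item $\Lambda^\circ$ is continuous and strictly increasing on $[0,\tau]$, with
$\Lambda^\circ(0)=0$ and $\Lambda^\circ(\tau)=1$.
\item Given $\bZ$, the vector $C=(C_1,\ldots,C_m)\in(0,\tau]^m$ is independent of
$(W,T_1^0,\ldots,T_m^0)$, and $\Pr(C_1=\cdots=C_m=\tau\mid\bZ)\ge c_0>0$.
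\item $W\in[0,\infty)$ is independent of $\bZ$, and $\Pr(W>0)>0$.
\end{enumerate}

The procedure is equivariant under increasing changes of time. We may
therefore take $\tau=1$ and $\Lambda^\circ(t)=t$. Unless otherwise indicated,
quantities are evaluated at $\theta^\circ$. Fix $\nu\ge1$ with
$\nu^{-1}\le r_j\le R\le\nu$. The letter $K$ denotes finite constants that may
depend on the true distribution and on the target. We write $\|\cdot\|$ and
$\ip{\cdot}{\cdot}$ for the norm and inner product of $L^2(P)$, where $P$ is the
law of the data of one family, and $\|\cdot\|_2$ for the norm of $L^2[0,1]$. The
notation $\tO(c_n)$ means $O_p(c_nn^\eta)$ for every $\eta>0$. The variation norm
of a function is its supremum norm plus its total variation. Where
measurability is in question, probabilities are outer probabilities.

It suffices to treat one target. Its derivative has the form
\begin{equation}\label{chidot}
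\dot\chi(v)=\chi_\beta^Tb+\int_0^1\chi_\Lambda a+\chi_L\{q(h_2)-q(h_1)\},
\end{equation}
where $\chi_\Lambda$ is a step function and $h_1,h_2\in(0,h^*)$. For any constant
$\alpha$, the directions
\begin{equation}\label{equiv}
(b,a,q)\quad\mbox{and}\quad(b,\ a-\alpha,\ q+\alpha hL'/L)
\end{equation}
give the same values of $Sv$ and $\dot\chi(v)$, because
$(hL')^{(N)}=hL^{(N+1)}+NL^{(N)}$. Adding a constant to $q$ adds that constant to
$Sv$, and changes neither (\ref{cscore}) nor $\dot\chi(v)$.

\subsection{Technical Preliminaries}
Each $\phi_k$ is positive and decreasing on $(0,\infty)$. Since
$\phi_k(h)=\E W^ke^{-hW}$ and $s^le^{-s}\le Ke^{-s/2}$, we have for fixed $k\ge0$
and $l\ge1$
\begin{equation}\label{phib}
h^l\phi_{k+l}(h)\le K\phi_k(h/2),\qquad
\int_y^\infty h^{l-1}\phi_{k+l}(h)\,dh\le K\phi_k(y/2).
\end{equation}
Put $g(h)=h\psi_0(h)$. Then $g>0$, and $g(0+)=0$ by dominated convergence. By
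(\ref{phib}), $g$, $hg'$ and $h^2g''$ are bounded on bounded sets.

Given $W$, the score for $(b,a)$ is a counting process martingale integral of
$b^TZ_j+a$. Since $S(b,a,0)$ is its conditional expectation given the data,
\begin{equation}\label{bdd}
\|S(b,a,0)\|^2\le\E\sum_j\delta_j\{b^TZ_j+a(T_j)\}^2 .
\end{equation}

For $t=(t_1,\ldots,t_m)$ and $F\subset\{1,\ldots,m\}$, write $H(t)=\sum_jr_jt_j$,
$\partial_F=\prod_{j\in F}(-\partial/\partial t_j)$ and
$$
p_F(t)=\partial_FL\{H(t)\}=\phi_{|F|}\{H(t)\}\prod_{j\in F}r_j .
$$
Given $(\bZ,C)$, $p_F$ is the density in $t_F$ of the outcome that exactly the
members of $F$ fail, with $t_j=C_j$ for $j\notin F$. Consequently, given
$(\bZ,C)$ and for $k\ge1$,
\begin{equation}\label{Hdens}
\mbox{$H$ has density at most $Kh^{k-1}\phi_k(h)$ on $\{N=k\}$.}
\end{equation}

For $0<\eps<1$ let $E_\eps=\{T_*>\eps\}$ and
$\Pi_\eps f=I(E_\eps)\{f-\E(f\mid E_\eps,\bZ)\}$. This is an orthogonal projection
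in $L^2(P)$. We have $\Pr(E_\eps\mid\bZ)\ge c_0L(\nu)$, and $\Pr(E_\eps)\to1$ as
$\eps\to0$. Hence $\Pi_\eps f\to f$ whenever $\E(f\mid\bZ)=0$.

Let $S^\eps v$ denote (\ref{cscore}) with landmark $\eps$, and let $c_z$ be its
centering term when $\bZ=z$. Define
$$
|v|_\eps^2=\|S^\eps v\|^2+\int_0^\eps a^2,\qquad
\sigma_z^2=\E\{(S^\eps v)^2\mid\bZ=z,\ C_1=\cdots=C_m=1\},
$$
and, for $t\in[\eps,1]^m$ and $H=H(t)$,
$$
V_z(t)=L(H)\{q(H)-c_z\}+L'(H)\sum_jr_j\{t_jb^Tz_j+A(t_j)\}.
$$

\begin{lem}
We have $\E(S^\eps v\mid\bZ,C)=0$, $S^\eps v=\Pi_\eps Sv$ and
$\E\sigma_{\bZ}^2\le\|S^\eps v\|^2/c_0$. For every $F$, and all fixed
$t_j\in[\eps,1]$, $j\notin F$,
\begin{equation}\label{key}
\int_{[\eps,1]^F}\frac{(\partial_FV_z)^2}{p_F}\,dt_F\le\sigma_z^2 .
\end{equation}
For empty $F$ this reads $V_z^2/L(H)\le\sigma_z^2$.
\end{lem}

\proof
On $E_\eps$, when $F$ is the set of failures, (\ref{score}) gives
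$S^\eps v=\partial_FV_z/p_F$. The fundamental theorem of calculus, applied in
each coordinate, gives for $\eps\le s_j\le C_j$
\begin{equation}\label{ftc}
\sum_F\int_{\prod_{j\in F}[s_j,C_j]}\partial_FV_z(t_F,C_{F^c})\,dt_F=V_z(s).
\end{equation}
Since $V_z(\eps,\ldots,\eps)=0$, the first two assertions follow. The third
follows from Assumption 4.

Now take all $C_j=1$ and apply the same identity in the coordinates outside
$F$ only. It shows that $\partial_FV_z(t)/p_F(t)$ is the conditional expectation
of $S^\eps v$ given failures at $t_j$ for $j\in F$ and $T_j\ge t_j$ for
$j\notin F$. Jensen's inequality yields (\ref{key}).
\qed

By Markov's inequality, any fixed set of values of $\bZ$ with positive
probability contains a $z$ with $\sigma_z\le K\|S^\eps v\|$. We use this
repeatedly.

\begin{lem}
For $2\eps\le x\le1$, let $\bar a_x$ be the mean of $a$ over $[\eps,x]$. Then
\begin{equation}\label{local}
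\phi_1(\nu x)\int_\eps^x(a-\bar a_x)^2\le K\|S^\eps v\|^2 .
\end{equation}
If $A(1)=0$ and $\eps$ is small enough, then
$|b|+\|a\|_2+|\dot\chi(v)|\le K|v|_\eps$. The constants do not depend on $v$,
$\eps$ or $x$.
\end{lem}

\proof
Choose $z$ with $m=M$ and $\sigma_z\le K\|S^\eps v\|$. The function $q$ cancels
from the difference
$$
r_1^{-1}\partial_{\{1\}}V_z-r_2^{-1}\partial_{\{2\}}V_z
=\phi_1(H)\{a(t_1)-a(t_2)+b^T(z_1-z_2)\}.
$$
Set the other coordinates equal to $\eps$. By (\ref{key}),
$$
\int_\eps^x\!\int_\eps^x\phi_1(H)\{a(t_1)-a(t_2)+b^T(z_1-z_2)\}^2dt_1dt_2
\le Kx\sigma_z^2 .
$$
The left side is at least $2(x-\eps)\phi_1(\nu x)\int_\eps^x(a-\bar a_x)^2$, which
proves (\ref{local}). If $A(1)=0$, then
$(1-\eps)|\bar a_1|=|A(\eps)|\le\eps^{1/2}|v|_\eps$. Taking $x=1$ therefore gives
$\|a\|_2\le K|v|_\eps$.

Next fix $h',h''\in(0,1/\nu)$ with $g(h')\ne g(h'')$. For any $z$ and $j$, put
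$t_l=\eps$ for $l\ne j$, and choose $t_j$ so that $H(t)=h\in\{h',h''\}$. By
(\ref{key}) with empty $F$,
$$
|q(h)-c_z-g(h)b^Tz_j|\le K(\sigma_z+\eps|b|+\|a\|_2).
$$
Subtracting the two cases shows that $b^Tz_j$ is within
$K(\sigma_z+\eps|b|+\|a\|_2)$ of a number that depends on neither $z$ nor $j$. By
Assumption 2, $|b|^2\le K\inf_c\E\sum_j(b^TZ_j-c)^2$. Hence $|b|\le K|v|_\eps$ for
small $\eps$.

Finally, choose $z$ with $R>\max(h_1,h_2)$ and $\sigma_z\le K\|S^\eps v\|$. Apply
(\ref{key}) with empty $F$ at points where $H=h_1$ and $H=h_2$. This gives
$|q(h_2)-q(h_1)|\le K|v|_\eps$, and (\ref{chidot}) completes the proof.
\qed

Consider the paths with parameters $\beta+sb$, $\Lambda+sA$ and $(1-cs)G+csG_1$,
where $s\downarrow0$, $c\ge0$ and $G_1$ has finite support. For $c=0$ they are
differentiable in quadratic mean when $W$ is observed, and hence also when it
is not. Mixing in $G_1$ multiplies the density by $1+cs(f_s-1)$, where $f_s$ is
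the likelihood ratio of $G_1$ to $G$. This ratio is continuous in $s$, and it is
uniformly bounded because $H$ is bounded. Thus all these paths are
differentiable in quadratic mean. Their scores are $S(b,a,c(L_1/L-1))$, where
$L_1$ is the transform of $G_1$, and they form a convex cone. Let $\mathcal T$ be
its closed linear span.

Call $v$ {\it admissible} if, for some constant $c$, $L(q+c)$ extends to an
infinitely differentiable function on $[0,\infty)$.

\begin{lem}
There is $\ell^*\in\mathcal T$ such that $\dot\chi(v)=\ip{\ell^*}{Sv}$ for every
admissible $v$. It satisfies $\E(\ell^*\mid\bZ,C)=0$ and is the efficient
influence function.
\end{lem}

\proof
Let $v$ be a linear combination of the path directions. By (\ref{equiv}) we may
arrange that $A(1)=0$. Lemma 2, with $\|S^\eps v\|\le\|Sv\|$ and $\eps\to0$, gives
$|\dot\chi(v)|\le K\|Sv\|$. The Riesz theorem provides $\ell^*$.

Every element of $\mathcal T$ has mean zero given $(\bZ,C)$. Thus $\ell^*$ is
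orthogonal to constants and to the scores for the law of $(\bZ,C)$, and it is
the efficient influence function. The identity now holds whenever $L(q+c)$ is a
polynomial in $e^{-h}$. Such polynomials are dense in $C^M[0,\nu]$, and
convergence in that space implies uniform convergence of the scores and
convergence of $\dot\chi$. So the identity holds for all admissible $v$.
\qed

The next lemma says that $\ell^*$ nearly represents $\dot\chi$ for the
conditional scores also, uniformly over directions.

\begin{lem}
There is $\omega(\eps)$, tending to zero with $\eps$, such that
$$
|\dot\chi(v)-\ip{\ell^*}{S^\eps v}|\le\omega(\eps)|v|_\eps
\quad\mbox{for every direction with }A(1)=0 .
$$
\end{lem}

\proof
Let $|v|_\eps\le1$, so that $|b|+\|a\|_2\le K$. The component $(b,0,0)$
contributes $\ip{\ell^*-\Pi_\eps\ell^*}{S(b,0,0)}$, which tends to zero uniformly.
We may therefore assume $b=0$ and $|v|_\eps\le K$. We shall alter $v$ below a
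scale $x$ so as to obtain an admissible direction with a controlled score.

\smallskip\noindent{\it (i) Choice of scale.}
Write $y=x/(2\nu)$. There are arbitrarily small $x$ such that
\begin{equation}\label{double}
\phi_k(y/4)\le K\phi_k(\nu x),\qquad k=0,\ldots,M,
\end{equation}
with $K$ independent of $x$. Indeed, $\Phi=\prod_{k=0}^M\phi_k$ satisfies
$\Phi(h)\le Kh^{-M^2}$ for $h\le1$, by (\ref{phib}). So the inequality
$\Phi(h)>(8\nu^2)^{M^2+1}\Phi(8\nu^2h)$ cannot hold for all small $h$. Where it
fails, take $y=4h$, and note that every ratio $\phi_k(h)/\phi_k(8\nu^2h)$ is at
least one.

Fix such an $x$, smaller than $h_1$, $h_2$ and the first positive jump point of
$\chi_\Lambda$. Let $\eps$ be sufficiently small in terms of $x$; in particular
$\nu\eps\le y/2$. Constants $K$ below do not depend on $x$, while constants $K_x$
may. Neither depends on $\eps$ or $v$.

\smallskip\noindent{\it (ii) The part of $a$ below $x$.}
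Put $\alpha=A(x)/x$, $d=(a-\alpha)I_{[0,x]}$ and $a^\sharp=(a-\alpha)I_{(x,1]}$. Let
$D$ and $A^\sharp$ be the integrals of $d$ and $a^\sharp$ from zero. Then $D=0$ on
$[x,1]$, and $\dot\chi(0,d,0)=0$. Since $|\alpha-\bar a_x|\le K_x\eps^{1/2}$,
(\ref{local}) and (\ref{double}) give
\begin{equation}\label{dsmall}
\phi_1(y/4)\int_\eps^xd^2\le K,\qquad\mbox{and also}\qquad
\sup_{t\ge\eps}D(t)^2\le x\int_\eps^xd^2 .
\end{equation}
We claim that for every $z$ and $F$, and all fixed $t_j\in[\eps,1]$, $j\notin F$,
\begin{equation}\label{dscore}
\int_{[\eps,1]^F}I(H\ge y)\Big\{\sum_{j\in F}d(t_j)
-\psi_k(H)\sum_jr_jD(t_j)\Big\}^2p_F\,dt_F\le K,\qquad k=|F| .
\end{equation}
For a term $d(t_j)^2$, integrate $I(H\ge y)p_F$ over the other coordinates in
$F$. The result is at most $K\phi_1(y)$ if $k=1$, and at most
$K\int_y^\infty h^{k-2}\phi_k(h)\,dh\le K\phi_1(y/2)$ if $k\ge2$. For the term in
$D$, use $\psi_k^2\phi_k\le\phi_{k+2}$. By (\ref{phib}), the integral of
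$I(H\ge y)\phi_{k+2}(H)$ is at most $K\phi_2(y/2)\le K\phi_1(y/4)/y$. Now
(\ref{dscore}) follows from (\ref{dsmall}). The expression in braces is
$S(0,d,0)$, so conditioning on $(\bZ,C)$ gives
\begin{equation}\label{dnorm}
\|S(0,d,0)\,I(E_\eps)I(H\ge y)\|\le K .
\end{equation}

\smallskip\noindent{\it (iii) Bounds on the frailty component.}
Choose $z_0$ with $m=M$ and $\sigma_{z_0}\le K$, and put
$u=L(q-c_{z_0})+\alpha hL'$. For every $z$,
\begin{equation}\label{Vz}
V_z=u(H)+L'(H)\sum_jr_j\{D(t_j)+A^\sharp(t_j)\}+(c_{z_0}-c_z)L(H).
\end{equation}
If $H\le2y$, then all $t_j\le x$ and the terms in $A^\sharp$ vanish. Use
(\ref{key}) and (\ref{dscore}) with empty $F$, first for $z_0$ and then for
general $z$. This gives
\begin{equation}\label{cz}
\sup_{[y,2y]}|u|\le K,\qquad|c_z-c_{z_0}|\le K(1+\sigma_z).
\end{equation}
Next use them for $z_0$ and $F=\{1,\ldots,k\}$, with the other coordinates equal
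to $\eps$. On $[y,2y]$, the image of $\prod_{j\in F}r_jdt_j$ under $H$ has density
$(h-R\eps)^{k-1}/(k-1)!$. Hence
\begin{equation}\label{ulocal}
\int_y^{2y}(u^{(k)})^2\le Ky^{1-k}\phi_k(y),\qquad k=0,\ldots,M,
\end{equation}
where the case $k=0$ comes from (\ref{cz}).

We also need a cruder bound on the interval $[2y,R-1/(2\nu)]$. For any $z$, the
image of Lebesgue measure on $[\eps,1]^m$ under $H$ has a symmetric unimodal
density. At distance $s\le1/(2\nu)$ from an endpoint of its support, this
density equals $s^{m-1}/\{(m-1)!\prod r_j\}$. It is therefore at least $1/K_x$ on
the interval. Integrate (\ref{key}) over the remaining coordinates, and use
(\ref{Vz}), (\ref{cz}) and $\|a-\alpha\|_2\le K_x$. Together with the case of empty
$F$, this gives
\begin{equation}\label{ucrude}
\sup_{[2y,R-1/(2\nu)]}u^2+\sum_{k=1}^m\int_{2y}^{R-1/(2\nu)}(u^{(k)})^2
\le K_x(1+\sigma_z^2).
\end{equation}

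\smallskip\noindent{\it (iv) Extension of $u$ to zero.}
Put $\mu_k=y^k\phi_k(y)$. By (\ref{phib}) and (\ref{double}), $\mu_{k+1}\le K\mu_k$
for $k<M$. By (\ref{ulocal}), $U(s)=u(ys)$ satisfies
$\int_1^2(U^{(k)})^2\le K\mu_k$. Thus $U^{(k)}(1)^2\le K(\mu_k+\mu_{k+1})\le K\mu_k$
for $k<M$.

Let $U_0$ be the Taylor polynomial of $U$ at 1 of degree $M-1$. Then
$(U_0^{(k)})^2\le K\mu_k$ on $[0,2]$. Also, the derivatives of $U-U_0$ of orders
$0,\ldots,M$ have squared $L^2[1,2]$ norms at most $K\mu_M$. Take a fixed smooth
$\zeta$ that is 0 on $[0,1]$ and 1 on $[2,\infty)$, and define
$$
u^\sharp(ys)=U_0(s)+\zeta(s)\{U(s)-U_0(s)\}.
$$
This function is smooth on $[0,\infty)$ and equals $u$ on $[2y,\infty)$. Moreover
\begin{equation}\label{usharp}
\sup_{[0,2y]}|u^\sharp|\le K,\qquad
\int_0^{2y}(u^{\sharp(k)})^2\le Ky^{1-k}\phi_k(y),\quad k=1,\ldots,M .
\end{equation}

\smallskip\noindent{\it (v) Conclusion.}
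The direction $v^\sharp=(0,a^\sharp,u^\sharp/L)$ is admissible, and
$\dot\chi(v^\sharp)=\dot\chi(v)$ by (\ref{equiv}) and the choice of $x$. Put
$f=Sv^\sharp$, so that $\dot\chi(v)=\ip{\ell^*}{f}$ by Lemma 3. We bound $f$ on
three sets.

On $\{H\le2y\}$ we have $f=u^{\sharp(N)}(H)/L^{(N)}(H)$. By (\ref{Hdens}),
(\ref{usharp}) and (\ref{double}),
$$
\|fI(H\le2y)\|^2\le K+K\sum_{k=1}^M\phi_k(y)/\phi_k(2y)\le K .
$$
On $E_\eps\cap\{H>2y\}$ we have
\begin{equation}\label{fid}
f=S^\eps v-S(0,d,0)+c_{\bZ}-c_{z_0},
\end{equation}
so the norm of $f$ on this set is at most $K$, by (\ref{dnorm}) and (\ref{cz}).
On the remaining set, $T_*\le\eps$ and $2y<H\le R-1/(2\nu)$. There the norm of $f$
is at most $K_x$, by (\ref{bdd}), (\ref{Hdens}) and (\ref{ucrude}).

On $E_x$, (\ref{fid}) applies and $S(0,d,0)=0$. Hence $\Pi_x(f-S^\eps v)=0$. Since
$\Pi_x\ell^*$ vanishes when $T_*\le\eps$,
$$
|\dot\chi(v)-\ip{\ell^*}{S^\eps v}|
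=|\ip{\ell^*-\Pi_x\ell^*}{f-S^\eps v}|
\le K\|\ell^*-\Pi_x\ell^*\|+K_x\|\ell^*I(T_*\le\eps)\| .
$$
Let $\eps\to0$, and then let $x\to0$ through values satisfying (\ref{double}).
\qed

\subsection{Consistency}
Write $\Delta(t)=\tilde\Lambda(t)-t$. We use without further comment that $\Pn-P$
is uniformly $O_p(n^{-1/2})$ over bounded Vapnik--Chervonenkis classes, their
finite sums and products, and their convex hulls (van der Vaart and Wellner,
1996, Chapters 2.6 and 2.10).

\medskip\noindent{\bf Claim A:} $\sup_t|\Delta(t)|=O_p(n^{-1/2})$. For any
nonrandom bounded Borel functions $f_n$, we have
$\int f_n\,d\Delta=O_p(n^{-1/2}\|f_n\|_2)$.

\medskip\proof
The criterion in Step I depends only on the projection of $\beta$ on the
smallest subspace that almost surely contains all $Z_j-Z_l$. With probability
tending to one it is uniformly strongly concave in this projection, over the
convex hull of $\mathcal B$. Its gradient at $\beta^\circ$ is an average of
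bounded terms with mean
$$
\E\sum_{j\ne l}\int_0^1W\frac{r_jr_l}{r_j+r_l}Y_j(t)Y_l(t)(Z_j-Z_l)\,dt=0 .
$$
Thus $w_j=r_j/R+O_p(n^{-1/2})$, uniformly over individuals. It follows that
\begin{equation}\label{Qn}
\sup_{s,t}|Q_n(t,[0,s])-Q(t,[0,s])|=O_p(n^{-1/2}),
\end{equation}
where
$$
Q(t,ds)=\kappa(t,s)\,ds,\qquad
\kappa(t,s)=\E\sum_{j\ne l}Wr_jr_lY_l(t)Y_j(s)/R .
$$
The kernel $\kappa$ is symmetric and bounded away from zero. By symmetry,
Lebesgue measure solves (\ref{balance}) with $Q$ in place of $Q_n$.

On $\mathcal I$ define the Markov kernel $\mathcal K(t,ds)=Q(t,ds)/Q(t,\mathcal I)$,
and define $\mathcal K_n$ similarly. Since $Q(t,\cdot)\ge Q(1,\cdot)$ and
$Q_n(t,\cdot)\ge Q_n(1,\cdot)$, both satisfy Doeblin's condition, the latter with
probability tending to one. Their unique stationary laws $\pi$ and $\pi_n$ are
proportional to $Q(t,\mathcal I)\,dt$ and $Q_n(t,\mathcal I)\,d\tilde\Lambda(t)$.

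For the indicator $f$ of an interval, put $e=\sum_{k\ge0}(\mathcal K^kf-\pi f)$.
Then $|e|\le K$ and $e=f-\pi f+\mathcal Ke$. Because $Y_l$ is monotone,
$\mathcal Ke$ has variation norm at most $K$, and therefore so does $e$. By
(\ref{Qn}) and integration by parts,
$$
\pi_nf-\pi f=\pi_n(\mathcal K_n-\mathcal K)e=O_p(n^{-1/2})
$$
uniformly in $f$. Divide $\pi_n$ by the monotone function $Q_n(\cdot,\mathcal I)$.
This shows that a suitable multiple of $\tilde\Lambda(t)-\tilde\Lambda(t_0)$ is
uniformly within $O_p(n^{-1/2})$ of $t-t_0$ on $\mathcal I$.

Equation (\ref{balance}) gives, for any $f$,
\begin{equation}\label{intf}
\int f\,d\tilde\Lambda=\Pn\sum_{j\ne l}\delta_jf(T_j)I(T_l>t_0)\,
\frac{w_l\{\tilde\Lambda(T_l)-\tilde\Lambda(t_0)\}}{Q_n(T_j,\mathcal I)} .
\end{equation}
Taking $f=I_{[0,t]}$ shows that the same multiple of $\tilde\Lambda(t)$ is
uniformly within $O_p(n^{-1/2})$ of $t$ on $[0,1]$. Since $\tilde\Lambda(1)=1$, the
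first assertion follows.

The fraction in (\ref{intf}) now equals
$r_l(T_l-t_0)/\{RQ(T_j,\mathcal I)\}+O_p(n^{-1/2})$, uniformly. With the fraction
replaced by this bounded leading term, the right side of (\ref{intf}) has mean
$\int f$. The measure $\E\sum_{j\ne l}I(T_l>t_0)\,dN_j(s)$ has density at most
$K\phi_1(t_0/\nu)$. So the leading term has variance at most $K\|f\|_2^2/n$, and
the remainder is $O_p(n^{-1/2})$ times a variable with mean at most $K\|f\|_2$.
\qed

\noindent{\bf Claim B:} $\tilde\beta-\beta^\circ=O_p(n^{-1/2})$.

\medskip\proof
Put $\xi_j^\circ=e^{\beta^TZ_j}T_j$. Let $\bar y$ and $\Gamma$ be defined as
$\bar Y$ and $\Gamma_n$, with $P$ and $\xi_j^\circ$ in place of $\Pn$ and $\xi_j$. By
Claim A, $|\xi_j-\xi_j^\circ|\le\eta_n=O_p(n^{-1/2})$ uniformly. Replacing $\xi$ by
$\xi^\circ$ alters an indicator in $\Gamma_n$ only when $\xi_j^\circ$ is within
$2\eta_n$ of $h$ or of the value with which it is compared. Since $h\phi_1(h)$ is
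bounded,
$$
\sup_{\beta,x}\Pn\sum_j\delta_j\xi_j^\circ I(|\xi_j^\circ-x|\le2\eta_n)
\le K\eta_n+O_p(n^{-1/2}).
$$
Therefore $\sup_{\beta,h,z}|\Gamma_n-\Gamma|=O_p(n^{-1/2})$.

Put $\lambda_j=\exp\{(\beta^\circ-\beta)^TZ_j\}$. Given $\bZ$, the hazard of failure
on the scale $\xi_j^\circ$ is $g(\lambda_jx)/x$. Hence
\begin{equation}\label{Gam}
\Gamma(\beta;h,z)=\int_0^h\E\sum_jI(\xi_j^\circ\ge x)\,e(x,Z_j)
\{I(Z_j\le z)\bar y(x,\infty)-\bar y(x,z)\}\,dx
\end{equation}
with $e(x,Z_j)=g(\lambda_jx)-g(x)$. Here $g(x)$ could be subtracted because a
function of $x$ alone contributes zero. In particular $\Gamma(\beta^\circ)=0$. By
dominated convergence, $\beta\mapsto\Gamma(\beta)$ is continuous in the supremum
norm. It is also differentiable at $\beta^\circ$, with derivative in direction $b$
given by (\ref{Gam}) at $\beta^\circ$ with $e=-xg'(x)b^TZ_j$.

For small $x$, every individual has $\xi_j^\circ\ge x$ with positive probability
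given $\bZ$. So if (\ref{Gam}) vanishes for all $h$ and $z$, then for almost every
small $x$ the variables $e(x,Z_j)$ almost surely equal one nonrandom number.

If $\Gamma(\beta)=0$, integrating against $dx/x$ shows that the values
$L(\lambda_jx)$ equal one nonrandom number. Since $L$ is strictly decreasing,
Assumption 2 gives $\beta=\beta^\circ$. If the derivative vanishes in direction
$b$, then $b=0$ by the same assumption, because $g$ is not constant on any
interval $(0,x)$. By compactness,
$|\beta-\beta^\circ|\le K\sup_{h,z}|\Gamma(\beta;h,z)|$ on $\mathcal B$, and the claim
follows.
\qed

By Claim A applied to the families set aside, $t_n\log n\to1$ in probability.
We condition on those families. By a subsequence argument, we may treat
$\eps=t_n$ as a nonrandom sequence with $\eps\log n\to1$. Put
$$
\mathcal H_n=[\eps/(2\nu),\ h^*+\eps].
$$
On this interval each $\phi_k$ is bounded away from zero and is at most a power
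of $\log n$. Multiplying $\tilde L$ by a constant does not affect (\ref{est}), so we
rescale it to have $\tilde L(h_n)=L(h_n)$. Let $\tilde q=\log(\tilde L/L)$.

\medskip\noindent{\bf Claim C:} For every $k\ge0$,
$\sup_{\mathcal H_n}|\tilde q^{(k)}|=\tO(n^{-1/2})$.

\medskip\proof
Given $\bZ$, the variable $R\min_jT_j^0$ has survival function $L$ and is
independently censored. So with $RT_*$ in place of $\xi_*$, the expression inside
(\ref{fitL}) has mean zero at the true $L$. We have $|\xi_*-RT_*|=O_p(n^{-1/2})$
uniformly, and $\phi_1$ and $\psi_0$ are at most $K/h_n$ on the relevant range.
Thus (\ref{fitL}) is $O_p(n^{-1/2}/h_n)$ at $L$, and hence also at $\tilde L$.
Subtracting,
$$
\sup_{h\ge h_n}\Big|\int_{h_n}^h\Pn I(\xi_*\ge x)\,d\tilde q(x)\Big|=\tO(n^{-1/2}).
$$
For any fixed $h'<h^*$, the integrand is monotone and, with probability tending
to one, bounded away from zero on $[0,h']$. Integration by parts gives
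$\tilde q=\tO(n^{-1/2})$ uniformly on $[h_n,h']$. The same bound holds for
$u=\tilde L-L$.

The function $u$ is analytic and bounded by 2 on $\{\mathrm{Re}\,z>h_n\}$. Apply
the two-constants theorem (Ransford, 1995, Section 4.3) in
$\{\mathrm{Re}\,z>h'/4\}\setminus[h'/2,h']$. For real $h>h'$ it gives
$$
|u(h)|\le2\Big(\sup_{[h'/2,h']}|u|/2\Big)^{\varpi(h/h')},
$$
where $\varpi$ is the harmonic measure of the slit. By scale invariance $\varpi$
depends only on $h/h'$, and it tends to one as $h/h'\downarrow1$. Since $h'$ may be
arbitrarily close to $h^*$, we get $\sup_{\mathcal H_n}|u|=\tO(n^{-1/2})$.

Cauchy's estimates give $|u^{(l)}|\le K\eps^{-l}$ on $\mathcal H_n$ for each fixed
$l$. Now use the interpolation inequality
$$
\|u^{(k)}\|_\infty\le K\big(\|u\|_\infty^{1-k/l}\|u^{(l)}\|_\infty^{k/l}+\|u\|_\infty\big)
$$
on $\mathcal H_n$, with $l$ arbitrarily large. It shows that every derivative of
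$u$ is $\tO(n^{-1/2})$, and the same follows for $\tilde q=\log(1+u/L)$.
\qed

\subsection{Asymptotic Normality and Efficiency}
We now prove Theorem 1. Let $\mathcal V_n$ be the span of the directions $v_k$.
All its elements have $A(1)=0$. For $v\in\mathcal V_n$, let $\gamma(v)$ be its vector
of coefficients. Then $|b|$, $\|a\|_2$ and the derivatives of $q$ up to order $M+2$
are at most $K|\gamma(v)|$.

\step{I}

We first record an approximation property. Suppose that $q$ and each of its
derivatives are $\tO(c_n)$ on $\mathcal H_n$. Then there are
$(0,0,q^\flat)\in\mathcal V_n$ and a constant $c$ with
\begin{equation}\label{approx}
|\gamma(0,0,q^\flat)|=\tO(c_n),\qquad
\|q-q^\flat-c\|_{C^M[\eps/\nu,h^*]}=\tO(c_n/J).
\end{equation}
To see this, multiply $q$ by a smooth cutoff that is supported in
$\mathcal H_n$, equals one on $[\eps/\nu,h^*]$, and has $k$th derivative
$O(\eps^{-k})$. As a function of $h/(1+h)$, the product is compactly supported in
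$(0,1)$, and each of its derivatives is $\tO(c_n)$. Its $l$th cosine coefficient is
therefore $\tO(c_n)l^{-k}$ for every fixed $k$. Truncating the series at $J$ gives
(\ref{approx}).

On $E_\eps$, both $H$ and $R\eps$ lie in $[\eps/\nu,h^*]$. So replacing $q$ by
$q^\flat$ changes $S^\eps v$ uniformly by $\tO(c_n/J)$, and changes $\dot\chi(v)$ by
the same order.

\step{II}

Let $\bD$ be the matrix in (\ref{est}) with $P$ and $\theta^\circ$ in place of $\Pn$
and $\tilde\theta$. Put $\gamma^*=\bD^{-1}\bd_{\theta^\circ}$. Let
$v^*=(b^*,a^*,q^*)\in\mathcal V_n$ have coefficients $\gamma^*$, and put
$\ell_n=S^\eps v^*$. These objects are nonrandom and depend on $n$. Define
$$
\iota v=(S^\eps v,\ aI_{[0,\eps]},\ \rho^{1/2}\gamma(v))
\in L^2(P)\oplus L^2[0,1]\oplus\mathbb{R}^{p+2J}.
$$
The definition of $\gamma^*$ says that
\begin{equation}\label{normal}
\ip{\iota v^*}{\iota v}=\dot\chi(v),\qquad v\in\mathcal V_n .
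\end{equation}
By Lemma 4, $|\ip{\iota v^*-(\ell^*,0,0)}{\iota v}|\le\omega(\eps)\|\iota v\|$ on
$\mathcal V_n$. Thus $\iota v^*$ is within $\omega(\eps)$ of the projection of
$(\ell^*,0,0)$ on $\iota\mathcal V_n$.

We show that the distance from $(\ell^*,0,0)$ to $\iota\mathcal V_n$ tends to zero.
Since $\ell^*\in\mathcal T$, it can be approximated as closely as desired by $Sv$,
where $v$ is a fixed linear combination of path directions. By (\ref{bdd}) we may
take $a$ to be a cosine polynomial, and by (\ref{equiv}) we may remove its
constant term. The resulting $q$ satisfies the hypothesis of Step I with $c_n=1$.
Hence $\iota(b,a,q^\flat)-(\Pi_\eps Sv,0,0)\to0$, while $\Pi_\eps Sv\to Sv$. We
conclude that
\begin{equation}\label{conv}
\|\ell_n-\ell^*\|\to0,\qquad\int_0^\eps(a^*)^2\to0,\qquad\rho|\gamma^*|^2\to0 .
\end{equation}

\step{III}

Each entry of $\bU_\theta$ is $I(E_\eps)$ times a smooth function of $\beta$,
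$\Lambda(T_j)$, $\Lambda(\eps)$, and the derivatives of $\log L$ up to order $M+1$ at
$H$ and $R\Lambda(\eps)$. Near the true values this function is $\tO(1)$, its first
derivatives are $\tO(J)$, and its second derivatives are $\tO(J^2)$, uniformly over
entries and observations. Also $P\bU_{\theta^\circ}=0$ by Lemma 1. Claims A--C and
Chebyshev's inequality give, in Euclidean and Frobenius norms,
$$
|\Pn\bU_{\tilde\theta}|=\tO(J^{3/2}n^{-1/2}),\quad
|\hat\bD-\bD|=\tO(J^2n^{-1/2}),\quad
|\bd_{\tilde\theta}-\bd_{\theta^\circ}|=\tO(J^{1/2}n^{-1/2}).
$$
The eigenvalues of $\hat\bD$ are at least $\rho=J^{-1/2}$, and
$|\gamma^*|\le KJ^{1/4}$ by (\ref{conv}). Therefore
\begin{equation}\label{gam}
|\hat\bD^{-1}\bd_{\tilde\theta}-\gamma^*|=\tO(J^{11/4}n^{-1/2}).
\end{equation}
Since $J^{17/4}=O(n^{17/40})$, it follows that
\begin{equation}\label{onestep}
\hat\chi=\chi(\tilde\theta)+\Pn\gamma^{*T}\bU_{\tilde\theta}+o_p(n^{-1/2}).
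\end{equation}

Taylor expansion gives, uniformly over observations,
$$
\gamma^{*T}\bU_{\tilde\theta}
=\ell_n+\dot\ell_n[\tilde\beta-\beta^\circ,\Delta,\tilde q]+\tO(J^{11/4}/n).
$$
The linear term $\dot\ell_n$ is a sum of a bounded number of products. In each, the
first factor is a nonrandom function of the family's data, bounded by
$\tO(J^{7/4})$. The second is a component of $\tilde\beta-\beta^\circ$, or one of
$\Delta(T_j)$, $\Delta(\eps)$, $\tilde q^{(k)}(H)$ and $\tilde q^{(k)}(R\eps)$. As a
function of one real argument, each second factor has supremum
$\tO(n^{-1/2})$ and variation $O_p(1)$.

A class of functions with bounded variation norm has $L^2$ bracketing entropy at
most $K/s$ at radius $s$. If its members are also bounded by $\delta$, the expected
supremum of $n^{1/2}|\Pn-P|$ over it is at most $K(\delta^{1/2}+n^{-1/2})$. The same
holds after multiplication by a fixed function bounded by one (van der Vaart and
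Wellner, 1996, Theorem 2.7.5 and Lemma 3.4.2). Hence
$$
(\Pn-P)\dot\ell_n[\tilde\beta-\beta^\circ,\Delta,\tilde q]
=\tO(J^{7/4}n^{-3/4})=o_p(n^{-1/2}).
$$

Identity (\ref{ftc}) does not require $L$ to be a Laplace transform. So the
conditional score has integral zero against the conditional likelihood along the
path defined by any smooth direction $v$. Differentiating this relation gives
\begin{equation}\label{info}
P\dot\ell_n[b,A,q]=-\ip{\ell_n}{S^\eps v}.
\end{equation}
Write $\dot\ell_n[0,\Delta,0]=\sum_jB_j\Delta(T_j)+B_0\Delta(\eps)$. By Fubini's
theorem,
\begin{equation}\label{Psi}
P\dot\ell_n[0,\Delta,0]=-\int\Psi_n\,d\Delta,\qquad
\Psi_n(t)=-\E\Big\{\sum_jB_jY_j(t)+B_0I(t\le\eps)\Big\}.
\end{equation}
Put $\tilde v=(\tilde\beta-\beta^\circ,0,\tilde q)$. By Claims A--C,
$\chi(\tilde\theta)-\chi(\theta^\circ)=\dot\chi(\tilde v)+\int\chi_\Lambda d\Delta+\tO(1/n)$.
Substituting in (\ref{onestep}), we obtain
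\begin{equation}\label{expand}
\hat\chi-\chi(\theta^\circ)=\Pn\ell_n
+\{\dot\chi(\tilde v)-\ip{\ell_n}{S^\eps\tilde v}\}
+\int(\chi_\Lambda-\Psi_n)\,d\Delta+o_p(n^{-1/2}).
\end{equation}

\step{IV}

We show that the second and third terms in (\ref{expand}) are negligible. By
Claim C, Step I applies to $\tilde q$ with $c_n=n^{-1/2}$. Put
$v^\flat=(\tilde\beta-\beta^\circ,0,\tilde q^\flat)$. By (\ref{normal}), the second term
equals
$$
\rho\gamma^{*T}\gamma(v^\flat)+\tO(n^{-1/2}/J)=\tO(J^{-1/4}n^{-1/2})=o_p(n^{-1/2}).
$$

For the third term we need the form of $\Psi_n$. From (\ref{score}), apart from
terms bounded by $\tO(|\gamma^*|)=\tO(J^{1/4})$,
$$
B_j=I(E_\eps)\{\delta_j(a^*)'(T_j)-\psi_N(H)r_ja^*(T_j)\},\qquad
B_0=I(E_\eps)\psi_0(R\eps)Ra^*(\eps).
$$
In (\ref{Psi}) we may replace $\psi_N(H)$ and $\psi_0(R\eps)$ by $W$, since they are
the conditional means of $W$ given the data and given $(E_\eps,\bZ)$,
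respectively. Integration by parts against the exponential law of $T_j^0$ gives
$$
\E\big[I(E_\eps)Y_j(t)\{\delta_j(a^*)'(T_j)-Wr_ja^*(T_j)\}\big]
=-a^*(t\vee\eps)\,\E\{I(E_\eps)Wr_jY_j(t)\}.
$$
For $t\le\eps$, the sum of these terms cancels the contribution of $B_0$. Thus
$$
\Psi_n=a^*y_nI_{(\eps,1]}+e_n,\qquad y_n(t)=\E\Big\{I(E_\eps)W\sum_jr_jY_j(t)\Big\},
$$
where $e_n$ has variation norm $\tO(J^{1/4})$. The function $y_n$ is nonincreasing
and lies between $1/K$ and $K/\eps$.

Put $w_n=y_nI_{(\eps,1]}+I_{[0,\eps]}+\rho$ and $a^\circ=(\chi_\Lambda-e_n-c)/w_n$, where
the constant $c$ is chosen so that $\int_0^1a^\circ=0$. Then $a^\circ$ has variation
norm $\tO(J^{1/4})$. By (\ref{info}) and (\ref{Psi}),
$\ip{\ell_n}{S^\eps(0,a,0)}=\int\Psi_na$ for smooth $a$. So (\ref{normal}) gives
$$
\int_0^1w_n(a^\circ-a^*)\,a=0\qquad\mbox{for all }(0,a,0)\in\mathcal V_n .
$$
Hence $a^*$ is the projection of $a^\circ$ on the first $J$ cosines in
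$L^2(w_n\,dt)$. The $l$th cosine coefficient of $a^\circ$ is $\tO(J^{1/4})/l$.
Comparison with the truncated cosine series therefore gives
$\|w_n(a^\circ-a^*)\|_2=\tO(J^{-1/4})$. Together with (\ref{conv}), this shows that
$$
\chi_\Lambda-\Psi_n-c=w_n(a^\circ-a^*)+a^*I_{[0,\eps]}+\rho a^*\longrightarrow0
\quad\mbox{in }L^2[0,1].
$$
These functions are nonrandom, and $\int d\Delta=0$. By Claim A, the third term in
(\ref{expand}) is $o_p(n^{-1/2})$.

\step{V}

Both $\ell_n$ and $\ell^*$ have mean zero. So (\ref{conv}) and (\ref{expand}) give
$$
\hat\chi-\chi(\theta^\circ)=\Pn\ell^*+o_p(n^{-1/2}).
$$
Restoring the $\lfloor n^{1/2}\rfloor$ families that were set aside changes the
average by $o_p(n^{-1/2})$. Joint normality follows from the central limit
theorem. Regularity and efficiency follow from Lemma 3 and van der Vaart (1998,
Lemma 25.23).

Finally, consider two targets, indexed by 1 and 2. We have
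$|\bd_{\theta^\circ}|\le K$ for each. By (\ref{gam}), (\ref{normal}) and (\ref{conv}),
$$
\bd_{1,\tilde\theta}^T\hat\bD^{-1}\bd_{2,\tilde\theta}
=\dot\chi_1(v_2^*)+o_p(1)=\ip{\iota v_1^*}{\iota v_2^*}+o_p(1)
=\E\ell_1^*\ell_2^*+o_p(1).
$$
This completes the proof of Theorem 1.
\qed

\subsection{Proof of Proposition 1}
Consider the path $(1-s)G+sG_w$, where $G_w$ is the point mass at $w\ge1$. Its
score is $w^Ne^{-wH}/\phi_N(H)-1$. By (\ref{Hdens}) and the bound
$\phi_k\ge\phi_k(\nu)$ on $(0,\nu]$, the squared norm of the score is at most
$$
K+K\sum_{k=1}^M\int_0^\infty w^{2k}e^{-2wh}h^{k-1}\,dh\le Kw^M .
$$
The derivative of $\mathrm{Var}(W)/(\E W)^2$ along the path is asymptotic to
$w^2/(\E W)^2$ as $w\to\infty$. By the convolution theorem, the limit law of a
regular estimator would have a normal convolution factor with variance at least
$w^{4-M}/K$ for all large $w$. For $M\le3$ no probability law has this property.
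\qed

\section{References}
\begin{description}
\item {\sc Chen, S.} (2010). Root-$N$-consistent estimation of fixed-effect panel
data transformation models with censoring. {\em J. Econometrics} {\bf 159},
222--234.
\item {\sc Gasperoni, F., Ieva, F., Paganoni, A. M., Jackson, C. H. and Sharples,
L.} (2020). Non-parametric frailty Cox models for hierarchical time-to-event
data. {\em Biostatistics} {\bf 21}, 531--544.
\item {\sc Glidden, D. V. and Vittinghoff, E.} (2004). Modelling clustered
survival data from multicentre clinical trials. {\em Statist. Med.} {\bf 23},
369--388.
\item {\sc Gorfine, M. and Zucker, D. M.} (2023). Shared frailty methods for
complex survival data: a review of recent advances. {\em Annu. Rev. Stat. Appl.}
{\bf 10}, 51--73.
\item {\sc Gorfine, M., Zucker, D. M. and Hsu, L.} (2006). Prospective survival
analysis with a general semiparametric shared frailty model: a pseudo full
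likelihood approach. {\em Biometrika} {\bf 93}, 735--741. Extended version, 2005:
arXiv:math/0505387.
\item {\sc Hahn, J.} (1994). The efficiency bound of the mixed proportional hazard
model. {\em Rev. Econ. Stud.} {\bf 61}, 607--629.
\item {\sc Hausman, J. A. and Woutersen, T.} (2014). Estimating a semi-parametric
duration model without specifying heterogeneity. {\em J. Econometrics} {\bf 178},
114--131.
\item {\sc Heckman, J. and Singer, B.} (1984). A method for minimizing the impact
of distributional assumptions in econometric models for duration data.
{\em Econometrica} {\bf 52}, 271--320.
\item {\sc Holt, J. D. and Prentice, R. L.} (1974). Survival analyses in twin
studies and matched pair experiments. {\em Biometrika} {\bf 61}, 17--30.
\item {\sc Honor\'e, B. E.} (1993). Identification results for duration models
with multiple spells. {\em Rev. Econ. Stud.} {\bf 60}, 241--246.
\item {\sc Horowitz, J. L.} (1999). Semiparametric estimation of a proportional
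hazard model with unobserved heterogeneity. {\em Econometrica} {\bf 67},
1001--1028.
\item {\sc Horowitz, J. L. and Lee, S.} (2004). Semiparametric estimation of a
panel data proportional hazards model with fixed effects. {\em J. Econometrics}
{\bf 119}, 155--198.
\item {\sc Hougaard, P.} (1986). Survival models for heterogeneous populations
derived from stable distributions. {\em Biometrika} {\bf 73}, 387--396.
\item {\sc Hsu, L., Gorfine, M. and Malone, K.} (2007). On robustness of marginal
regression coefficient estimates and hazard functions in multivariate survival
analysis of family data when the frailty distribution is mis-specified.
{\em Statist. Med.} {\bf 26}, 4657--4678.
\item {\sc Murphy, S. A.} (1994). Consistency in a proportional hazards model
incorporating a random effect. {\em Ann. Statist.} {\bf 22}, 712--731.
\item {\sc Murphy, S. A.} (1995). Asymptotic theory for the frailty model.
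{\em Ann. Statist.} {\bf 23}, 182--198.
\item {\sc Negahban, S., Oh, S. and Shah, D.} (2017). Rank centrality: ranking
from pairwise comparisons. {\em Oper. Res.} {\bf 65}, 266--287.
\item {\sc Parner, E.} (1998). Asymptotic theory for the correlated gamma-frailty
model. {\em Ann. Statist.} {\bf 26}, 183--214.
\item {\sc Ransford, T.} (1995). {\em Potential Theory in the Complex Plane}.
Cambridge: Cambridge University Press.
\item {\sc Ridder, G. and Woutersen, T. M.} (2003). The singularity of the
information matrix of the mixed proportional hazard model. {\em Econometrica}
{\bf 71}, 1579--1589.
\item {\sc Tsiatis, A. A.} (1990). Estimating regression parameters using linear
rank tests for censored data. {\em Ann. Statist.} {\bf 18}, 354--372.
\item {\sc van der Vaart, A. W.} (1996). Efficient maximum likelihood estimation
in semiparametric mixture models. {\em Ann. Statist.} {\bf 24}, 862--878.
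\item {\sc van der Vaart, A. W.} (1998). {\em Asymptotic Statistics}. Cambridge:
Cambridge University Press.
\item {\sc van der Vaart, A. W. and Wellner, J. A.} (1996). {\em Weak Convergence
and Empirical Processes}. New York: Springer.
\item {\sc Woutersen, T.} (2000). Consistent estimators for panel duration data
with endogenous censoring and endogenous regressors. Working paper.
\item {\sc Zeng, D. and Lin, D. Y.} (2007). Maximum likelihood estimation in
semiparametric regression models with censored data (with discussion).
{\em J. R. Statist. Soc.} {\bf B 69}, 507--564.
\end{description}

\end{document}
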